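\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eqr}[1]{(\ref{#1})}

\title{Stable minimal submanifolds have no thin necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
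Near a plane of higher multiplicity, the sheets of a minimal submanifold can be joined by thin necks. We show that stability excludes such necks in every dimension and codimension, with no assumption on the singular set: a stable stationary integral varifold with multiplicity at most $Q$ and small tilt-excess $\cE$ lies within $C\sqrt{\cE}$ of $Q$ parallel planes.

This gives a stable Bernstein theorem in all codimensions. A proper stable minimal submanifold in a slab, or one whose height grows more slowly than every power, is a union of parallel planes. Complex curves show that no positive power can be allowed. It also follows that Almgren's higher integrability estimate and strong approximation theorem for area-minimizing currents hold for all stable integral varifolds.
\end{abstract}

\maketitle

\section{Introduction}

Allard's theorem \cite{Al} describes a minimal submanifold that is close to a plane of multiplicity one. In higher multiplicity the sheets can be connected by necks, as in a scaled-down catenoid. Two ways of excluding necks were found around 1980. Schoen and Simon \cite{SS} used stability. They tested the second variation with a function times the unit normal, which restricts the argument to hypersurfaces. Almgren \cite{A} worked in any codimension. He removed necks by comparison with competitors, which requires the submanifold to minimize area.

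Here we show that stability suffices in every codimension. Together with the volume bound of Colding and Minicozzi \cite{CM1}, this leads to a Bernstein theorem for stable submanifolds that are confined in space.

Throughout, $n\ge2$, points of $\RR^n\times\RR^k$ are written $(x,y)$, and $B_r(x)$ is a ball in $\RR^n$. Varifolds have locally finite mass. A stationary integral varifold $\Sigma^n$ is \emph{stable} if the second variation of its mass is nonnegative for every smooth compactly supported vector field on the ambient space. Examples are properly immersed stable minimal submanifolds, area-minimizing currents with integer or mod $p$ coefficients, and varifold limits of these. The tilt of $\Sigma$ at a point is
\[
E=\sum_{l=1}^k|\nabla^Ty_l|^2 .
\]

\subsection{Necks}
A neck is thin when the sheets that it joins are much further apart than the square root of the tilt-excess. The main theorem says that a stable varifold has no such neck.

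\begin{Thm}\label{t:neck}
Given $n$, $k$ and $Q$, there are $\epsilon>0$ and $C$ with the following property. If $\Sigma^n\subset B_2\times\RR^k$ is a stable stationary integral varifold with
\[
\Vol(\Sigma)\le \left(Q+\tfrac12\right)|B_2|\qquad\text{and}\qquad \cE=\int_\Sigma E\le\epsilon ,
\]
then there are $c_1,\dots,c_Q\in\RR^k$ so that
\[
\spt\Sigma\cap(B_1\times\RR^k)\subset\bigcup_{i=1}^Q\big\{|y-c_i|\le C\sqrt{\cE}\big\}.
\]
\end{Thm}

Without stability, the known bound is $C\,\cE^{1/n}|\log\cE|^{1-1/n}$, and catenoids show that $C\sqrt\cE$ is false in every dimension \cite{Me,BDD}. For area-minimizing currents, height estimates of this kind are due to De Lellis--Minter--Skorobogatova \cite{DMS} and Krummel--Wickramasekera \cite{KW}. For stable hypersurfaces with restrictions on the singular set, the sheets are even smooth \cite{SS,W,Be}. In multiplicity two and any codimension, Becker-Kahn--Minter--Wickramasekera \cite{BMW} obtain regularity from a topological hypothesis that forbids necks.

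\subsection{Stable Bernstein in all codimensions}
The height of $\Sigma^n\subset\RR^{n+k}$ at radius $R$ is
\[
\mathfrak h(R)=\sup\{|y|\,:\,(x,y)\in\spt\Sigma,\ |x|\le R\}.
\]

\begin{Thm}\label{t:bern}
Let $\Sigma^n\subset\RR^{n+k}$ be a stable stationary integral varifold of any dimension and codimension. If $\mathfrak h(R)=O(R^\beta)$ for every $\beta>0$, then $\Sigma$ is a finite sum of planes parallel to $\RR^n$. In particular, a connected properly immersed stable minimal $n$-manifold in the slab $\{|y|\le1\}$ is a plane.
\end{Thm}

Nothing is assumed about volume growth, curvature, topology, orientability or singularities. The theorem follows from a gap in the possible growth rates:

\begin{Thm}\label{t:gap}
There is $\alpha=\alpha(n,k,Q)>0$ with the following property. Suppose that $\Sigma^n\subset\RR^{n+k}$ is a stable stationary integral varifold with density at most $Q$ at infinity and $\mathfrak h(R)=o(R)$. Then either $\Sigma$ is a finite sum of planes parallel to $\RR^n$, or $\liminf_{R\to\infty}R^{-\alpha}\,\mathfrak h(R)>0$.
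\end{Thm}

Complete two-sided stable minimal hypersurfaces are flat up to $\RR^7$; see \cite{HLW} and the references there. Colding and Minicozzi \cite{CM1} proved flatness in every dimension for properly immersed two-sided stable hypersurfaces with sublinear height. In higher codimension, their rigidity results concern surfaces: stable surfaces in $\RR^4$, through Micallef's theorem \cite{M}, and minimal disks with slowly growing height \cite{CM2}.

\subsection{Almgren's estimates}
The main analytic estimate in Almgren's regularity theory \cite{A}, as reformulated by De Lellis and Spadaro \cite{DS2}, is a higher integrability of the excess of an area-minimizing current. It yields a multivalued Lipschitz approximation with superlinear error. Both statements fail for stationary varifolds \cite{BDD}. Hirsch and Spolaor \cite{HS} proved them for stationary two-valued Lipschitz graphs. They hold for every stable varifold:

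\begin{Thm}\label{t:almgren}
There are $\epsilon,\alpha,\gamma>0$ and $C$, depending on $n,k,Q$, so that the following hold for $\Sigma$ as in Theorem \ref{t:neck}.
\begin{enumerate}
\item $\int_{\Sigma\cap(B_1\times\RR^k)}E^{1+\gamma}\le C\,\cE^{1+\gamma}$.
\item There are $G\subset B_{1/4}$ and a multivalued function on $B_{1/4}$ with Lipschitz constant at most $C\cE^\gamma$ whose graph agrees with $\Sigma$ over $G$. Both $|B_{1/4}\setminus G|$ and the mass of $\Sigma$ over $B_{1/4}\setminus G$ are at most $C\,\cE^{1+\gamma}$.
\item If $x\in B_1$ and $\sqrt\cE\le r\le\frac18$, then the part of $\Sigma$ over $B_r(x)$ lies within $C r^\alpha\sqrt\cE$ of $Q$ planes parallel to $\RR^n$.
\end{enumerate}
\end{Thm}

\subsection{Sharpness}
\begin{itemize}
\item Tilted planes show that the power $\sqrt\cE$ in Theorem \ref{t:neck} is optimal.
\item The product of $\{w^Q=z\}\subset\CC^2$ with $\RR^{n-2}$ is smooth, minimizes area, and has height $R^{1/Q}$. Thus, when $k\ge2$, no positive power can be allowed in Theorem \ref{t:bern}, and $\alpha\le1/Q$ in Theorem \ref{t:gap}. Our proof uses compactness and does not give a value for $\alpha$.
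\item Properness cannot be replaced by completeness, since there are complete bounded complex curves \cite{J}.
\item Stability must include variations that move the singular set. Two catenoidal ends that meet a flat disk at equal angles form a stationary varifold whose regular part consists of three minimal graphs. It lies in a slab when $n\ge3$.
\end{itemize}

\subsection{Organization}
The variation that destabilizes a neck is a dilation in two horizontal directions. Testing stability with a dilation goes back to Derrick \cite{De}; cf. \cite{CFRS}. The difficulty is visible in the product of $\RR^{n-2}$ with a two-dimensional catenoid of waist $f$. Its height is $h\approx f|\log f|$ and its tilt-excess is $d\approx f^2|\log f|$, but the dilation gains only $f^2\approx d^2/h^2$. We must therefore find a place where a given neck is straight with an error much smaller than its tilt-excess.

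We argue by induction on $Q$. Section \ref{s:tilt} derives the consequences of the height estimate that will be used in lower multiplicity. Section \ref{s:conc} shows that the normalized tilt of a sequence of thin stable necks has a limit that satisfies a monotonicity formula. In Section \ref{s:thin}, we choose the thinnest neck among all points and scales and show that it is straight to the required order. Section \ref{s:unst} shows that this neck is unstable. Sections \ref{s:conc}--\ref{s:unst} assume $n\ge3$. Surfaces and the remaining theorems are treated in Section \ref{s:bern}.

\section{Tilt and height}\label{s:tilt}

Stability plays no role in this section. Constants may depend on $n,k,Q$. We use freely the monotonicity formula, the mean value inequality, the constancy theorem and Allard's compactness theorem \cite{Al,Si}.

\subsection{Stationary varifolds with small tilt}
We say that $\Sigma$ \emph{lies over} an open set $U\subset\RR^n$ if it is a stationary integral varifold in $U\times\RR^k$ with finite mass over compact subsets of $U$. Its support is then compact over compact sets, so vector fields need no cutoff in $y$.

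An integral with no measure displayed is taken with respect to the mass of $\Sigma$, and $\int_W$ means the integral over $W\times\RR^k$. Let $P$ be the projection to the tangent plane, and define a symmetric $n\times n$ matrix $S$ by $\xi\cdot S\xi=|(I-P)\xi|^2$ for $\xi\in\RR^n$. Then $0\le S\le I$ and $\tr S=E$. The nonzero eigenvalues of $S$ are those of the matrix $(\nabla^Ty_l\cdot\nabla^Ty_m)$. For $W\subset U$, set
\[
\nu(W)=\int_W1,\qquad \sigma(W)=\int_WS,\qquad e(W)=\int_WE,
\]
and let $D(x,r)=r^{2-n}e(B_r(x))$. The set of heights over $W$ is
\[
Y(W)=\{y:(x,y)\in\spt\Sigma\text{ for some }x\in W\}.
\]
We call $\Sigma$ \emph{$(Q,\epsilon)$-flat} over $B_r(x)$ if $\nu(B_r(x))\le(Q+\frac12)|B_r|$ and $e(B_r(x))\le\epsilon r^n$.

A \emph{piece} of $\Sigma$ is its restriction to a relatively open and closed subset of its support. Pieces are stationary, and they are stable if $\Sigma$ is. If $Y(U)$ is covered by $N$ balls of radius $s$, then $\Sigma$ is a sum of at most $N$ pieces, each with heights of diameter at most $2Ns$. We say that $\Sigma$ \emph{splits} over $B_r(x)$ if its part over this ball is a sum of two pieces that both meet $B_{r/2}(x)\times\RR^k$. Otherwise, it is \emph{joined} over $B_r(x)$.

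For $\xi\in\RR^n$ and $v\in\RR^k$, we have
\begin{equation}\label{e:cross}
|\xi\cdot Pv|\le(\xi\cdot S\xi)^{1/2}|v|\le\sqrt E\,|\xi||v| .
\end{equation}
Let $\xi(x)$ and $\varphi(x)$ have compact support. The first variations along $F(y)\xi(x)$ and $\varphi(x)(y-c)$ give
\begin{gather}
\int F(y)\,(\dv\xi-S:D\xi)=-\int\xi\cdot P\nabla F,\label{e:inner}\\
\int\varphi E=-\int\nabla\varphi\cdot P(y-c)=\frac12\int|y-c|^2\,(\Delta\varphi-S:D^2\varphi).\label{e:outer}
\end{gather}

We need the Lipschitz approximation of Almgren \cite{A} for stationary varifolds, in the form of \cite[Theorem 1.11 and Lemma 2.3]{BDD}.

\begin{Thm}\label{t:lip}
There are $\epsilon_0>0$ and $C$ so that if $\Sigma$ is $(Q,\epsilon_0)$-flat over $B_4$, then the following holds for some integer $0\le q\le Q$ and each $t\le\epsilon_0$. Let $G$ be the set of $x\in B_1$ such that $e(B)\le t|B|$ for every ball $B\subset B_4$ containing $x$. Over $G$, the varifold agrees, with multiplicity, with the graph of a $q$-valued function on $B_1$ with Lipschitz constant at most $Ct^{1/(2n)}$. Moreover,
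\[
|B_1\setminus G|+\nu(B_1\setminus G)\le C\,e(B_4)/t .
\]
\end{Thm}

\begin{Lem}\label{l:basic}
Let $B\subset U'\Subset U$, where $B$ is a ball and $U',U$ are open and connected. There are $\epsilon>0$ and $C$, depending also on these sets, with the following property. Suppose that $\Sigma$ lies over $U$, $\nu(B)\le(Q+\frac34)|B|$ and $\cE=e(U)\le\epsilon$. Then there are an integer $0\le q\le Q$ and points $c_1,\dots,c_q\in\RR^k$ so that, with $h=\max|c_i-c_l|$:
\begin{enumerate}
\item $|\nu-q\,dx|(U')\le C\cE$.
\item On $Y(U')$ we have $\min_i|y-c_i|\le C\cE^{1/(n+2)}$ and $|y-c_1|\le C(h+\sqrt\cE)$. If $q=0$, then $Y(U')$ is empty.
\item If $|\varphi|\le1$ is supported in $U'$, then
\[
\Big|\int F(y)\varphi-\sum_iF(c_i)\int\varphi\,dx\Big|\le C\big(\sqrt\cE\,\Lip F+\cE\sup|F|\big).
\]
\item If $\Sigma$ is joined over $B$, then $|y-c_1|$ takes every value in the interval $(C\sqrt\cE,\,h/2-C\sqrt\cE)$ on $Y(B)$. In particular, $h\le C\cE^{1/(n+2)}$.
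\end{enumerate}
\end{Lem}

We call $q$ the \emph{multiplicity}. It is additive over pieces.

\begin{proof}
Two bump functions with the same integral differ by the divergence of a field with compact support in $U$. By \eqr{e:inner} with $F=1$, their integrals against $\nu$ differ by at most $C\cE$. Hence a connected neighborhood $U''$ of $\overline{U'}$ is a fixed finite union of balls over whose quadruples $\Sigma$ is $(Q+1,C\cE)$-flat.

On each of these balls, Theorem \ref{t:lip} with $t=\epsilon_0$ gives a multivalued function with Dirichlet energy at most $C\cE$. By the Poincar\'e inequality for such functions \cite{DS1}, it is within $C\sqrt\cE$ in $L^2$ of a constant. Comparing on overlaps, we can use the same constant $(c_1,\dots,c_q)$ on every ball. This gives (1), (3), $q\le Q$, and
\[
\int_{U''}\min\{1,\min_i|y-c_i|^2\}\le C\cE .
\]
A ball of radius $s$ centered on the support has mass at least $cs^n$, which gives the first bound in (2). The second follows from the mean value inequality for $|y-c_1|^2$.

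Applying (3) to $F=(C'\sqrt\cE-|y-c_i|)_+$ with $C'$ large shows that each $c_i$ is within $C'\sqrt\cE$ of a height over the half ball. An omitted value in (4) would therefore split $\Sigma$ over $B$. The bound for $h$ now follows from (2).
\end{proof}

The next lemma isolates the set where the tilt is large.

\begin{Lem}\label{l:stop}
There is $\epsilon_1>0$ with the following property. Let $\Sigma$ be $(Q,\epsilon_1)$-flat over $B_2$ with multiplicity $q$, let $\cE=e(B_2)$, and let $400^n\cE\le t\le\epsilon_1$. Let $\Omega_t$ be the set of $x\in B_{3/2}$ with $e(B_r(x))>tr^n$ for some $r\le\frac14$, and let $r_x$ be the supremum of these $r$. Then $e(B_{r_x}(x))=tr_x^n$, so $r_x\le(\cE/t)^{1/n}$, and $\Sigma$ is $(Q,t)$-flat over $B_r(x)$ for $r_x\le r\le\frac14$. Over $B_{3/2}\setminus\Omega_t$, we have $E\le Ct$ almost everywhere. For $R\le\frac32$ and $0\le\gamma\le1$,
\begin{gather}
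|\Omega_t\cap B_R|+\nu(\Omega_t\cap B_R)\le Ct^{-1-\gamma}\int_{B_{R+1/4}}E^{1+\gamma},\label{e:bad}\\
\big|\nu-q\,dx-\tfrac12e\big|(B_R)\le C\int_{B_{R+1/4}}E^2 .\label{e:taylor}
\end{gather}
\end{Lem}

\begin{proof}
The equality at $r_x$ holds since $e(B_r(x))$ is nondecreasing and left continuous in $r$. Apply Lemma \ref{l:basic}(1) on successive dyadic scales. It shows that $\nu(B_r(x))/|B_r|$ stays within $\frac14$ of $q$ down to $r=r_x$, and for all $r\le\frac14$ if $x\notin\Omega_t$.

In particular, $\nu$ is absolutely continuous off $\Omega_t$. The projection to $\RR^n$ has Jacobian
\[
\det(I-S)^{1/2}=1-\tfrac12E+O(E^2).
\]
By the area formula and Lebesgue differentiation, almost every fiber off $\Omega_t$ has $E\le Ct$ at each of its points and has $q$ points counted with multiplicity. This gives \eqr{e:taylor} off $\Omega_t$.

Cover $\Omega_t\cap B_R$ by balls $B_{5r_x}(x)$ with the $B_{r_x}(x)$ disjoint. Each carries mass at most $Cr_x^n$, and H\"older's inequality gives $t^{1+\gamma}r_x^n\le C\int_{B_{r_x}(x)}E^{1+\gamma}$. This proves \eqr{e:bad}. Taking $t=\epsilon_1$ and $\gamma=1$ completes the proof of \eqr{e:taylor}.
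\end{proof}

\subsection{Consequences of the height estimate}
A \emph{class} is a collection of varifolds lying over open sets that is closed under translations, dilations, shrinking the base and passing to pieces. A class \emph{satisfies $(N_Q)$} if Theorem \ref{t:neck}, for this $Q$, holds with the class in place of the stable varifolds. Every class satisfies $(N_0)$.

\begin{Pro}\label{p:cons}
If a class satisfies $(N_Q)$, then there are $\epsilon,\gamma,\theta\in(0,\frac14)$ and $C$ so that each $\Sigma$ in the class that is $(Q,\epsilon)$-flat over $B_2$ has the following properties. Here $\cE=e(B_2)$ and $\theta^{2\alpha}=\frac12$.
\begin{enumerate}
\item $\int_{B_1}E^{1+\gamma}\le C\cE^{1+\gamma}$.
\item $D(0,2\theta)\le\frac12D(0,2)$.
\item If $x\in B_1$ and $\sqrt\cE\le r\le\frac18$, then $D(x,r)\le Cr^{2\alpha}\cE$ and $Y(B_r(x))$ is covered by $Q$ balls of radius $Cr^\alpha\sqrt\cE$.
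\end{enumerate}
\end{Pro}

\begin{proof}
The proof of (1) follows Gehring \cite{G}; cf. \cite{DS2,HS}. Let $t$ be as in Lemma \ref{l:stop} and below a small constant, let $x\in\Omega_t$, and set $r=r_x$. By $(N_Q)$, the part of $\Sigma$ over $B_{2r}(x)$ is a sum of pieces with heights of diameter at most $Cr\sqrt t$. The first equality in \eqr{e:outer}, applied to each piece, gives
\[
tr^n\le C\sqrt t\int_{B_{2r}(x)}\sqrt E .
\]
For a large constant $\Lambda$, the sets $\{E\le t/\Lambda\}$ and $\{E>\Lambda t\}$ contribute at most $C\Lambda^{-1/2}tr^n$ to the right side. Thus $tr^n$ is bounded by a constant times the integral of $E$ over the part of $\{t/\Lambda<E\le\Lambda t\}$ above $B_{2r}(x)$.

Let $J(t,R)=\int_{B_R}E\,1_{\{E>t\}}$. Up to a null set, $\{E>\Lambda t\}$ lies over $\Omega_t$. For $R\le\frac32$ and $R'=R+2(\cE/t)^{1/n}$, Vitali's covering lemma gives
\[
J(\Lambda t,R)\le C\big(J(t/\Lambda,R')-J(\Lambda t,R)\big).
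\]
That is, $J(\Lambda t,R)\le\frac{C}{C+1}J(t/\Lambda,R')$. Iterate this, starting from a large multiple of $\cE$. The losses of radius have a small sum, so $J(t,1)\le C\cE(\cE/t)^{2\gamma}$ for some $\gamma>0$. Since $E\le n$, this bound extends to all $t$, and integrating it gives (1).

For (2), write the part of $\Sigma$ over $B_1$ as a sum of pieces with heights of diameter at most $C\sqrt\cE$. Let $\tau=4^{-N}$. Let $\varphi$ be a cutoff for $B_{1/2}\subset B_1$ times $(|x|^2+\tau^2)^{1-n/2}$, or times $\log(2/(|x|^2+\tau^2))$ if $n=2$. Then $\Delta\varphi\le C$, so \eqr{e:outer} gives
\[
\sum_{i=1}^ND(0,4^{-i})\le C\cE+C(N)\cE^2\le C\cE
\]
once $\epsilon$ is small depending on $N$. This is a local form of the weighted tilt bound in \cite{CM1}. It follows that $D(0,4^{-i})\le C\cE/N$ for some $i<N$. Apply $(N_Q)$ at this scale, and then apply \eqr{e:outer} at scale $\tau$ to the resulting pieces. We get $D(0,\tau)\le C\cE/N$, which is (2) for $N$ large.

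For (3), iterate (2) at $x$. As long as $r\ge\sqrt\cE$, the bound obtained gives $r^{-2}D(x,r)\le C\cE^\alpha$, so flatness persists as in Lemma \ref{l:stop}. The covering follows from $(N_Q)$.
\end{proof}

We will need the following description of blow-ups.

\begin{Lem}\label{l:blow}
Let $\Sigma_j$ lie over a connected open set $\Omega$ and have multiplicity $q$. Suppose that $f_j\to0$ and that $e_j/f_j^2$ is locally bounded. Suppose also that over each ball $B\Subset\Omega$, for $j$ large, $\Sigma_j$ is a sum of two pieces of multiplicity at most $Q$ from a class satisfying $(N_Q)$. Then, along a subsequence,
\[
\sigma_j/f_j^2\to\sum_{i=1}^{kq}\nabla u_i\otimes\nabla u_i\,dx,\qquad u_i\in W^{1,2}_{\rm loc}(\Omega).
\]
Set $w=\sum|\nabla u_i|^2$. Each $u_i$ is a difference of superharmonic functions $v$ with $|\nabla v|^2\le Cw$. Whenever $B_{2r}(x)\Subset\Omega$,
\begin{equation}\label{e:RH}
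\Big(r^{-n}\int_{B_r(x)}w^{1+\gamma}dx\Big)^{\frac1{1+\gamma}}\le Cr^{-n}\int_{B_{2r}(x)}w\,dx .
\end{equation}
\end{Lem}

\begin{proof}
Use Theorem \ref{t:lip}, with $t$ fixed, on small balls. By Proposition \ref{p:cons}(1) and \eqr{e:bad}, the exceptional sets have measure and mass $o(f_j^2)$, and $\int E^2=o(f_j^2)$. Moreover, any limit of $e_j/f_j^2$ is absolutely continuous, with a density satisfying \eqr{e:RH}.

Fix a coordinate $y_l$, and let $v_{j,1}\le\dots\le v_{j,q}$ be the $l$-th coordinates of the values of the approximation. These functions are Lipschitz, and on overlapping balls they agree off the exceptional sets. Thus there are constants $a_{j,i}$ so that $(v_{j,i}-a_{j,i})/f_j$ subconverges weakly in $W^{1,2}$ on each ball to a function $u_i$ defined on $\Omega$. By Proposition \ref{p:cons}(3) and Morrey's lemma, $u_i$ is locally $C^\alpha$. We may assume that each $(a_{j,i}-a_{j,i'})/f_j$ converges in $[-\infty,\infty]$.

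Fix $x_0\in\Omega$. Put two indices in the same group when the numbers $a_{j,i}+f_ju_i(x_0)$ differ by $o(f_j)$. Each group is an interval of indices, and within it the functions $u_i-u_i(x_0)$ are ordered. Over $B_r(x_0)$, for $j$ large, $y_l$ takes values in a bounded number of intervals of length $Cr^\alpha f_j$. Hence, over a small ball about $x_0$, the varifold $\Sigma_j$ is a sum of pieces, one for each group. On each piece, $y_l$ is within $Cf_j$ of the corresponding $a_{j,i}$.

Since $y_l$ is harmonic on each piece, the sum of the $u_i$ in a group is harmonic near $x_0$. The sum of the lowest $m$ of the functions $u_i-u_i(x_0)$ in a group is at most $m$ times the average over the group, with equality at $x_0$. So each partial sum $u_1+\dots+u_i$ is touched from above at $x_0$ by a harmonic function. As $x_0$ is arbitrary, the partial sums are superharmonic.

It remains to prove strong convergence. At almost every $x_0$, the $u_i$ are differentiable in the $L^2$ sense, and the ordering forces the gradients in a group to agree there. Apply the reverse Poincar\'e inequality on the corresponding piece to the affine function
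\[
y_l-a_{j,i}-f_ju_i(x_0)-f_j\nabla u_i(x_0)\cdot(x-x_0).
\]
It shows that the limit of the measures $|\nabla v_{j,i}/f_j-\nabla u_i|^2dx$ gives $B_r(x_0)$ mass $o(r^n)$. This limit is absolutely continuous, so it vanishes. On a graph $y=v(x)$, we have $S=\sum_l\nabla v_l\otimes\nabla v_l+O(E^2)$. Summing over the sheets and over $l$ finishes the proof.
\end{proof}

If the height estimate fails, then there is a thin neck:

\begin{Lem}\label{l:fail}
Suppose that a class satisfies $(N_{Q-1})$ but not $(N_Q)$, and let $0<\delta\le1$. Then the class contains $\Sigma_j$ that lie over $B_{100}$, have multiplicity at most $Q$, are joined over $B_\delta$, and have
\[
\cE_j=e_j(B_{100})\to0,\qquad \cE_j/h_j^2\to0 .
\]
Here $h_j$ is given by Lemma \ref{l:basic} with $U'=B_{50}$.
\end{Lem}

\begin{proof}
Take $\Sigma_j$ that is $(Q,1/j)$-flat over $B_2$ and such that $Y(B_1)$ is not covered by $Q$ balls of radius $j\,e_j(B_2)^{1/2}$. Call a ball $B$ controlled along a subsequence if $Y(B)$ is covered by a bounded number of balls of radius $C\,e_j(B_2)^{1/2}$.

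The ball $B_{3/2}$ is not controlled along any subsequence. Otherwise, $\Sigma_j$ would be a sum over it of pieces with heights of diameter at most $C\,e_j(B_2)^{1/2}$. Each piece that meets $B_1\times\RR^k$ has positive multiplicity, so there would be at most $Q$ of those.

Set $r=1/200$. After passing to a subsequence, there is $x\in\overline B_{3/2}$ so that $B_{\delta r/2}(x)$ is not controlled along any further subsequence. If $\Sigma_j$ split over $B_{\delta r}(x)$, both pieces would have positive multiplicity, and so both would be $(Q-1,o(1))$-flat. This is excluded by $(N_{Q-1})$. Rescale $B_{100r}(x)$ to $B_{100}$. Lemma \ref{l:basic}(2) then forces $\cE_j/h_j^2\to0$.
\end{proof}

\section{Concentration of the tilt}\label{s:conc}

From here through Section \ref{s:unst}, we assume that $n\ge3$ and that stable varifolds satisfy $(N_{Q-1})$. In this section we study the limit of the tilt along a sequence of thin necks. The limit plays the role of the defect measure for harmonic maps; cf. \cite{L}.

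\begin{Def}
A \emph{neck sequence} over a convex open set $U$ consists of stable $\Sigma_j$ over $U$ with multiplicity $q\le Q$, and numbers $d_j>0$, so that $e_j/d_j$ is locally bounded, $h_j\to0$ and $d_j/h_j^2\to0$.
\end{Def}

Here $h_j$ is from Lemma \ref{l:basic}. Changing $U'$ changes $h_j$ only by $O(\sqrt{d_j})$.

We always pass to a subsequence so that $\sigma_j/d_j\to\sigma$, and we write $e=\tr\sigma$. We also arrange that over each rational ball $B\Subset U$, either $\Sigma_j$ splits for all large $j$ or it is joined for all large $j$. The \emph{neck set} $K$ is the complement in $U$ of the union of the balls of the first kind. For $j$ large, the two pieces in a splitting have multiplicity between $1$ and $Q-1$, so splitting passes to each fixed smaller ball. The neck set has two properties.
\begin{itemize}
\item[(K1)] Fix $r>0$ and a compact subset of $U$. For $j$ large, $\Sigma_j$ is joined over every ball in this compact set that contains some $B_r(x)$ with $x\in K$.
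\item[(K2)] If $B\Subset U\setminus K$ is a ball, then $\Sigma_j$ splits over $B$ for $j$ large.
\end{itemize}
For (K1), cover the relevant part of $K$ by finitely many small rational balls. For (K2), a finite covering and $(N_{Q-1})$ show that $Y(B)$ lies in a bounded number of balls of radius $C\sqrt{d_j}=o(h_j)$. Now use Lemma \ref{l:basic}(4).

\begin{Pro}\label{p:limit}
Suppose that a neck sequence has $\liminf_{r\to0}r^{2-n}e(B_r(x))>0$ at each $x\in K$. Then
\begin{equation}\label{e:C1}
\dv(e\,I-2\sigma)=0 .
\end{equation}
Moreover, if $\overline B_{2r}(x)\subset U\setminus K$ and $0\le\varphi\in C_c^\infty(U)$ equals one on $B_r(x)$, then
\begin{equation}\label{e:C2}
e(B_r(x))^2\le C_1\,r^{2-n}\,e(\overline B_{2r}(x))\,|\spt\varphi|\int\nabla\varphi\otimes\nabla\varphi:d\sigma ,
\end{equation}
where $C_1=C_1(n,k,Q)$.
\end{Pro}

By \eqr{e:taylor}, the main point is to show that $\int E^2=o(d_j)$.

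\subsection{Balanced varifolds}
Let $\|S\|$ be the largest eigenvalue of $S$, and set
\[
\Gamma=(2\|S\|-E)_+\le E .
\]
A varifold is \emph{balanced} if $\Gamma=0$ almost everywhere. Complex submanifolds are examples.

\begin{Lem}\label{l:bal}
Balanced varifolds satisfy $(N_Q)$ for every $Q$.
\end{Lem}

\begin{proof}
Otherwise, take the least $Q$ for which this fails and the sequence from Lemma \ref{l:fail} with $\delta=1$. For $c\in\RR^k$ and $s>0$,
\[
\dv_\Sigma\nabla\log(|y-c|^2+s)=2\,\frac{E(|y-c|^2+s)-2|P(y-c)|^2}{(|y-c|^2+s)^2}\ge0 .
\]
Summing over $c=c_i$, exponentiating and letting $s\to0$, we get the mean value inequality for $F=\prod_{i=1}^q|y-c_i|^{1/q}$. By Lemma \ref{l:basic}(4), $F\ge c\,h_j$ somewhere over $B_1$. On the other hand, parts (2) and (3) of that lemma give
\[
\int_{B_2}F\le Ch_j^{1-1/q}\Big(\int_{B_2}\min_i|y-c_i|\Big)^{1/q}\le Ch_j^{1-1/q}\,\cE_j^{1/(2q)}=o(h_j).
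\]
This is a contradiction.
\end{proof}

\begin{Lem}\label{l:almost}
If a neck sequence has $\int E\,\Gamma=o(d_j)$ over compact sets, then $\int E^2=o(d_j)$ over compact sets.
\end{Lem}

\begin{proof}
After scaling, it is enough to treat $B_1$, with $B_2\Subset U$. Fix a small $t>0$. We claim that there is $\tau>0$ so that every $\Sigma$ that is $(Q,t)$-flat over $B_{20}$ and has $\int_{B_{20}}E\Gamma\le\tau$ satisfies
\begin{equation}\label{e:nearbal}
\int_{B_5}E^2\le Ct^{1+\gamma},
\end{equation}
with $C$ and $\gamma$ independent of $t$. Indeed, consider a sequence with $\tau\to0$. By Lemma \ref{l:basic}(2), we can translate pieces vertically so that the heights over $B_{15}$ are bounded. A varifold limit is balanced, so Lemma \ref{l:bal} and Proposition \ref{p:cons}(1) apply to it over $B_{12}$. This proves the claim.

Divide the points $x\in\Omega_t\cap B_1$ into two sets, according to whether or not $\int_{B_{20r_x}(x)}E\Gamma>\tau r_x^n$. Cover the first set by balls $B_{100r_x}(x)$ with the $B_{20r_x}(x)$ disjoint. It contributes at most $C\tau^{-1}\int_{B_2} E\Gamma=o(d_j)$ to $\int E^2$. Cover the second by balls $B_{5r_x}(x)$ with the $B_{r_x}(x)$ disjoint. By \eqr{e:nearbal}, it contributes at most $Ct^\gamma d_j$. The complement of $\Omega_t$ contributes at most $Ctd_j$. Let $t\to0$.
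\end{proof}

\subsection{Second variation along the neck set}
Set $A=I-S$. The first and second variations along a horizontal field $\xi(x)$ are $\int A:D\xi$ and $\int\cB_A(D\xi,D\xi)$, where
\begin{equation}\label{e:second}
\cB_A(M,M')=\tr(AM)\tr(AM')-\tr(AMAM')+\tr(AM^TSM');
\end{equation}
see \cite[\S9]{Si}. Let $\Pi$ be an orthogonal projection of $\RR^n$ of rank two. Let $a_1,a_2$ be the eigenvalues of $\Pi A\Pi$ on the range of $\Pi$, and let $E''=\tr((I-\Pi)S)$. Expanding \eqr{e:second} gives
\begin{align}
A:\Pi-\cB_A(\Pi,\Pi)&=(a_1-a_2)^2,\label{e:id1}\\
(n-1)\,A:\Pi-\cB_A(\Pi,I)&=(a_1-a_2)^2+(a_1+a_2)E''+2|\Pi A(I-\Pi)|^2.\label{e:id2}
\end{align}
Let $R_\Pi$ denote the right side of \eqr{e:id2}. If $R_\Pi=0$, then either $a_1=a_2=0$ and $1$ is a multiple eigenvalue of $S$, or $E''=0$ and $S$ is a multiple of $\Pi$. In both cases $\Gamma=0$. By compactness, for each $t>0$ there is $C_t$ with
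\begin{equation}\label{e:GR}
E\,\Gamma\le tE+C_tR_\Pi .
\end{equation}

To use these identities, we need vector fields whose derivative is close to $\Pi$ on the neck set. The next lemma provides them. It uses the tangent space of a measure from \cite{BBS}.

\begin{Lem}\label{l:BBS}
Let $\lambda$ be a finite measure on an open set $U'\subset\RR^n$, and let $K$ be a Borel set on which $\liminf_{r\to0}r^{2-n}\lambda(B_r(x))>0$. There is a measurable field $\Pi(x)$ of rank two orthogonal projections on $K$ so that, for each bounded Borel function $\psi$ vanishing off $K$, the field $\psi\Pi$ is a limit in $L^2(\lambda)$ of fields $D\xi$ with $\xi\in C_c^\infty(U';\RR^n)$.
\end{Lem}

\begin{proof}
Consider the vector fields $w\in L^2(\lambda)$ with $\dv(w\lambda)=g\lambda$ for some $g\in L^2(\lambda)$. Take a countable dense set $w_i$ of these, and let $T(x)$ be the span of the $w_i(x)$. A field orthogonal to all gradients is such a $w$, with $g=0$. Hence each $v\in L^2(\lambda)$ with $v(x)\perp T(x)$ is a limit of gradients. It suffices to show that $\dim T\le n-2$ almost everywhere on $K$, since we can then choose $\Pi$ with range in $T^\perp$.

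Let $x\in K$ be a Lebesgue point of all the $w_i$ and of their divergences, and fix a small $\tau>0$. The lower density bound gives $r_m\to0$ with
\[
\lambda(B_{\tau r_m}(x))\ge\tau^{n-3/2}\lambda(B_{r_m}(x)).
\]
Rescale $B_{r_m}(x)$ to $B_1$ and normalize the mass to one. A weak limit has mass at most one, gives $\overline B_\tau$ mass at least $\tau^{n-3/2}$, and is invariant along $T(x)$. If $\dim T(x)\ge n-1$, then $\overline B_\tau$ has mass at most $C\tau^{n-1}$. This is impossible for $\tau$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit}]
Work over $U'\Subset U$. For constant matrices $M,M'$, consider the signed measures
\begin{align*}
W&\mapsto d_j^{-1}\Big(\int_WA:M-q|W|\tr M\Big),\\
W&\mapsto d_j^{-1}\Big(\int_W\cB_A(M,M')-q|W|\,\cB_I(M,M')\Big).
\end{align*}
They are bounded by Lemma \ref{l:basic}(1). Their limits can be written $a_x(M)\lambda$ and $b_x(M,M')\lambda$, with $\lambda\ge e$ finite and $a,b$ bounded. Both $\dv\xi$ and $\cB_I(D\xi,D\xi)$ have Lebesgue integral zero. Stationarity and stability therefore give
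\begin{equation}\label{e:limstab}
\int a_x(M)\,d\lambda=0,\qquad\int b_x(M,M)\,d\lambda\ge0
\end{equation}
for $M=D\xi$. By Lemma \ref{l:BBS}, these also hold for $M=D\xi+\psi\Pi$.

It follows that $a_x(\Pi)=0$ and $b_x(\Pi,\Pi)\ge0$ almost everywhere on $K$. The relations \eqr{e:id1}--\eqr{e:GR} pass to the densities of the limit measures for a countable dense set of constant projections. By continuity, they hold at almost every $x$ for all projections, including $\Pi(x)$. From \eqr{e:id1}, we get $b_x(\Pi,\Pi)=0$ on $K$. Thus $\psi\Pi$ is a null vector of the nonnegative form in \eqr{e:limstab}, and it is orthogonal to every $D\xi$. This gives $b_x(\Pi,I)=0$ almost everywhere on $K$. By \eqr{e:id2} and \eqr{e:GR}, the limit of the measures $W\mapsto d_j^{-1}\int_WE\Gamma$ is at most $te$ on $K$ for each $t>0$. So it vanishes on $K$.

This limit also vanishes off $K$, by (K2), $(N_{Q-1})$ and Proposition \ref{p:cons}(1). Lemma \ref{l:almost} and \eqr{e:taylor} now give $(\nu_j-q\,dx)/d_j\to e/2$. Equation \eqr{e:C1} follows from \eqr{e:inner} with $F=1$.

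For \eqr{e:C2}, use (K2) and $(N_{Q-1})$ to cover $Y(B_r(x))$ by $2Q$ balls of radius $CD_j(x,2r)^{1/2}$. For each $l$, choose a nondecreasing $F:\RR\to\RR$ with $|F|\le CD_j(x,2r)^{1/2}$ and $F'(y_l)=1$ on these balls. The first variation along $\varphi F(y_l)\partial_{y_l}$ and \eqr{e:cross} give
\[
\int_{B_r(x)}|\nabla^Ty_l|^2\le CD_j(x,2r)^{1/2}\int(\nabla\varphi\cdot S\nabla\varphi)^{1/2}.
\]
Sum over $l$, apply the Cauchy--Schwarz inequality, and let $j\to\infty$.
\end{proof}

\section{The thinnest neck}\label{s:thin}

Write $x=(x',x'')\in\RR^2\times\RR^{n-2}$, let $\Pi x=x'$, and let $L=\{x'=0\}$. The goal of this section is to find a neck sequence that resembles the product of a catenoid with $L$, with errors of the order of the squared flux.

\begin{Pro}\label{p:straight}
If stable varifolds do not satisfy $(N_Q)$, then there is a neck sequence over $B_2$ with $K=L\cap B_2$, with $\sigma=\frac12e\,\Pi$, and with $e$ a positive constant times $\cH^{n-2}$ on $L$. Moreover, with $f_j=d_j/h_j$ and for all small $\tau>0$,
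\begin{gather}
\int_{B_2}|x'|^2\,de_j\le Cf_j^2,\label{e:moment}\\
\limsup_{j}f_j^{-2}\,e_j(B_2\cap\{|x'|>\tau\})\le C\log\tfrac1\tau,\label{e:shell}\\
\limsup_{j}f_j^{-2}\int_{L\cap B_1}\Big(\min_{b\in\RR^2}\tau^{-n}\int_{B_\tau(a)}|x'-b|^2\,de_j\Big)da\le C\log\tfrac1\tau .\label{e:thick}
\end{gather}
\end{Pro}

The proof uses three small constants $\rho,\delta,\kappa$, which will be chosen in this order.

\subsection{Boxes}
Let $Z_0,Z_1,\dots$ be independent and uniformly distributed in the ball of radius $\frac34$ in $\RR^{n-2}$. Let $\chi$ be the density of $\sum4^{-i}Z_i$, and set $\chi_r=r^{2-n}\chi(\cdot/r)$. The function $\chi$ is smooth, radial, nonincreasing in the radius, and positive exactly on the open unit ball. With $\EE$ denoting expectation,
\begin{equation}\label{e:refine}
\chi_r=\EE\,\chi_{r/4}(\cdot-rZ_0).
\end{equation}
Fix a smooth, radial, nonincreasing function $\zeta$ on $\RR^n$ that equals $1$ on $B_{10}$, equals $\frac12$ on $B_{25}\setminus B_{15}$, is positive on $B_{30}$, and vanishes outside. Fix also a smooth probability density $\phi$ supported in $B_{1/4}$.

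A \emph{box} $G$ consists of a center $x_0$, a radius $r$, an $(n-2)$-plane through $x_0$, and a point $z$. We require $z$ to be within $r/4$ of $x_0+20rv$ for some unit normal $v$ to the plane. In coordinates in which the plane is parallel to $L$, set $\zeta_G=\zeta((x-x_0)/r)$ and
\begin{align*}
m(G)&=\int\chi_r(x''-x_0'')\,\zeta_G\,de,\\
\Var(G)&=\min_{b\in\RR^2}r^{-n}\int_{B_{r/4}(x_0)}|x'-b|^2\,de,\\
H(G)&=\min_{c\in\RR^k}r^{-n}\int|y-c|^2\,\phi\Big(\frac{x-z}r\Big).
\end{align*}
All three scale like the square of a length, and $\Var\le C_0m$ with $C_0=C_0(n)$. We assume that $2C_0\kappa\le\delta\le\frac18$.

Take the sequence from Lemma \ref{l:fail}. Call a box \emph{admissible} for $\Sigma_j$ if:
\begin{itemize}
\item $B_{30r}(x_0)\subset B_{30}$ and $H(G)>0$;
\item $\nu_j(B_{\delta r}(x_0))\le(Q+\frac12)|B_{\delta r}|$ and $m(G)\le\epsilon_2r^2$;
\item $\Sigma_j$ is joined over $B_{\delta r}(x_0)$.
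\end{itemize}
Here $\epsilon_2=\epsilon_2(\delta)$ is small enough that, after normalizing the box, Lemma \ref{l:basic} applies with $U'=\{|x''|<0.9,\ |x|<25\}$. Set $p=n+2$. Parts (2) and (4) of that lemma give $H\le Cr^2(m/r^2)^{2/p}$. In particular, $H^{p/2}\le Cm$ and $H\le C$. Consequently,
\[
\Lambda_j=\inf_{G\text{ admissible}}\frac{m(G)-\kappa\Var(G)}{H(G)^p}
\]
is positive, and $H$ is bounded away from zero along a minimizing sequence. We can therefore choose an admissible box $G_0$ so that, with $H_j=H(G_0)$ and $d_j=\Lambda_jH_j^p$,
\begin{equation}\label{e:top}
m(G_0)-\kappa\Var(G_0)\le d_j+d_j^2/H_j .
\end{equation}

For $j$ large, a box with center $0$ and radius one is admissible. By Lemma \ref{l:basic}, its $H$ is comparable to $h_j^2$, while every admissible box has $H\le Ch_j^2$. Thus
\[
d_j/H_j=\Lambda_jH_j^{p-1}\le C\cE_j/h_j^2\to0 .
\]

Move and rescale $\Sigma_j$ so that $G_0$ has center $0$, radius one and plane $L$, and rescale $d_j$ and $H_j$ accordingly. Set
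\[
U=\{|x''|<1,\ |x|<30\}.
\]
We still have $H_j\le C$, so $d_j\to0$. From now on, $h_j$ refers to the rescaled varifold over $U$. By Lemma \ref{l:basic}, $h_j\to0$, and $H_j$ is comparable to $h_j^2$. So we have a neck sequence over $U$. Part (3) of that lemma gives $H(G)/H_j\to1$, uniformly for boxes with radius bounded below and $B_{r/4}(z)$ in a fixed compact subset of $U$.

Define the \emph{defect} of a box by
\[
\df(G)=m(G)-d_j\,(H(G)/H_j)^p .
\]
By \eqr{e:top}, $\df(G_0)\le\kappa\Var(G_0)+Cf_j^2$. For $j$ large,
\begin{equation}\label{e:key}
\df(G)\ge\kappa\Var(G)\ge0
\end{equation}
holds for all boxes with radius bounded below such that $B_{30r}(x_0)\subset B_{30}$, $\dist(x_0,K)\le\delta r/2$, and $B_{\delta r}(x_0)$ and $B_{r/4}(z)$ lie in a fixed compact subset of $U$. Indeed, by (K1), such a box is admissible unless $m(G)>\epsilon_2r^2$. In the latter case, \eqr{e:key} holds because $d_j\to0$.

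\subsection{The neck set has no gaps}
A \emph{configuration} on an open set is a nonnegative symmetric matrix-valued Radon measure $\sigma$, with trace $e$, together with a relatively closed set $K$. It is required to satisfy \eqr{e:C1}, \eqr{e:C2} and
\begin{equation}\label{e:C3}
m(G)\ge1\quad\text{whenever $x_0\in K$ and $\overline B_{30r}(x_0)$ lies in the open set}.
\end{equation}
The limit of our neck sequence satisfies \eqr{e:C3} by \eqr{e:key}. By Proposition \ref{p:limit}, it is a configuration on $U$. By (K2) and \eqr{e:top}, it has
\begin{equation}\label{e:nearmin}
K\cap\overline B_\delta\ne\emptyset,\qquad\int_U\chi(x'')\,\zeta\,de\le1+\delta .
\end{equation}

\begin{Lem}\label{l:onto}
Given $\rho>0$, there is $\delta>0$ so that every configuration on $U$ with \eqr{e:nearmin} has the following property. For each $a\in L$ with $|a|\le1-\rho$, there is $x(a)\in K$ with $x(a)''=a$ and $|x(a)'|\le\rho/100$.
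\end{Lem}

\begin{proof}
Configurations are preserved by the rescalings $r^{2-n}\sigma(x+r\,\cdot)$. They are also preserved by weak limits, where the sets $K$ converge locally in the Hausdorff sense. Testing \eqr{e:C1} with radial fields gives the monotonicity formula
\[
R^{2-n}e(B_R)-r^{2-n}e(B_r)=2\int_{B_R\setminus B_r}|x|^{-n}\,x\otimes x:d\sigma .
\]
Let $\Theta(x,r)$ be $e(B_r(x))$ divided by the volume of an $(n-2)$-ball of radius $r$, and let $\Theta(x)$ be its limit as $r\to0$.

Suppose that $\Theta(0,r)$ is constant for $r<R$. Then $\sigma x=0$ in $B_R$. Testing \eqr{e:C1} with $\varphi(x)x$ shows that $e$ is homogeneous of degree $n-2$ there. Using \eqr{e:C2} with $\varphi$ radial shows that $e$ vanishes on $B_R\setminus K$. This applies to every tangent configuration. Together with \eqr{e:C3}, it gives $K=\{\Theta>0\}$ for all configurations.

We claim that $\Theta\ge1$ on $K$. Take a tangent configuration at a point of $K$, and let $V$ be the largest subspace along which its trace is invariant. If its neck set has a point outside $V$, take a tangent there. This enlarges $V$ and does not increase the density at the origin. After finitely many steps the neck set equals $V$. Then $e$ is a multiple of the volume measure on $V$, homogeneity gives $\dim V=n-2$, and \eqr{e:C3} shows that the multiple is at least one.

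Next, suppose that $0\in K$ and $\Theta(0,R)\le1$. Then $e$ agrees in $B_R$ with its tangent at $0$. For this tangent, $\Theta(x,r)\equiv1$ at each point $x$ of the neck set. So $e$ is homogeneous about both $0$ and $x$, and hence $x\in V$. Thus, in $B_R$, the set $K$ is an $(n-2)$-plane and $e$ is its volume measure. By compactness, we get the following for each $\omega>0$. If $x\in K$ and $\Theta(x,2r)$ is close enough to one, then $K$ is within $\omega r$ of an $(n-2)$-plane in $B_r(x)$ in the Hausdorff sense.

Now take configurations $(\sigma_i,K_i)$ that satisfy \eqr{e:nearmin} with $\delta_i\to0$. A limit has $0\in K$ and
\[
\int\chi(|x|)\,de\le\int\chi(|x''|)\,\zeta\,de\le1 ,
\]
where we regard $\chi$ as a function of the radius. The left side is an average of $\Theta(0,r)\ge1$ with a weight whose support reaches $r=1$. Hence $\Theta(0,r)=1$ for $r<1$, and in $B_1$ the set $K$ is a plane and $e$ is its volume measure. Equality forces $\chi(|x''|)=\chi(|x|)$ on $K\cap B_1$. Letting $|x|\to1$ shows that the plane is $L$.

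It follows that $\Theta_i(x,r)\to1$ uniformly for $x\in K_i\cap B_{1-\rho/2}$ and $r\le\rho/4$. So $K_i$ is Reifenberg flat in this region, with constant tending to zero. Reifenberg's theorem, \cite{R} or \cite[Theorem 1.1]{DT}, says the following. Suppose that a closed set is within $\omega r$ of an $(n-2)$-plane in every ball of radius $r\le10s$ centered on the set within $10s$ of one of its points $x$. If $\omega$ is small, then the disk of radius $s/2$ about $x$ in the plane for $B_{10s}(x)$ has a continuous map into the set that moves points by at most $s/100$.

Apply this with $s=\rho/1000$ at a point of $K_i$ closest to $a$. For $i$ large, the plane is close to $L$. By Brouwer's theorem, the image of the map meets the fiber $\{x''=a\}$, and it does so within $\rho/100$ of $a$.
\end{proof}

Fix $\rho=4^{-N}$ with $N\ge6$, take $\delta$ from the lemma, and choose $x(a)$ to be Borel in $a$.

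\subsection{Passing to smaller boxes}
Let $v$ be the unit normal belonging to $G_0$. Apart from $G_0$, the boxes in this subsection have plane parallel to $L$ and $z=x_0+20rv$. A \emph{child} $G'$ of such a box $G$ is a random box with radius $r/4$ and center $x_1$, where
\[
x_1''=x_0''+rZ_0,\qquad|x_1'-x_0'|\le r/200 .
\]
We have $\zeta_G=1$ on the support of $\zeta_{G'}$. Thus, by \eqr{e:refine},
\[
s(G):=m(G)-\EE\,m(G')=\EE\int\chi_{r/4}(x''-x_1'')\,(\zeta_G-\zeta_{G'})\,de_j\ge0 .
\]
The next lemma shows that this loss of tilt pays for the change in height, up to an error of order $f_j^2$.

\begin{Lem}\label{l:step}
Suppose that the radius of $G$ is bounded below and that
\[
W_G=\{|x''-x_0''|\le0.9r,\ 4r\le|x'-x_0'|\le21r\}
\]
lies in a fixed compact subset of $U$. Then, for $j$ large,
\[
\EE\df(G')+\tfrac12s(G)\le\df(G)+Cf_j^2 .
\]
The constant depends on the compact set and on $\delta$, but not on $r$ or $\kappa$.
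\end{Lem}

\begin{proof}
On $W_G$ we have $\zeta_G-\zeta_{G'}\ge\frac12$, so $r^{2-n}e_j(W_G)\le Cs(G)$. The convex hull of the supports of the bump functions in $H(G)$ and $H(G')$ lies in the interior of $W_G$. The difference of these bump functions is therefore $\dv\xi$, with $\xi$ supported in $W_G$ and $|\xi|+r|D\xi|\le Cr^{1-n}$.

Apply \eqr{e:inner} with $F=|y-c|^2$, where $c$ is the minimizer for either box. Since $|y-c|\le Ch_j$, we get for $j$ large that
\[
|H(G')-H(G)|\le Ch_j^2r^{-n}e_j(W_G)+Ch_j\big(r^{2-n}e_j(W_G)\big)^{1/2}\le Ch_j\sqrt{s(G)} .
\]
So the term $d_j(H/H_j)^p$ changes by at most $Cf_j\sqrt{s(G)}\le\frac12s(G)+Cf_j^2$.
\end{proof}

Let $G^i$ be the $i$-th descendant of $G$, formed with independent $Z_0,Z_1,\dots$. Let $r_i$ be its radius and $a_i$ the $x''$ component of its center. Summing the lemma and using \eqr{e:refine} gives
\begin{equation}\label{e:sum}
\EE\df(G^i)+\frac12\,\EE\int\chi_{r_i}(x''-a_i)(\zeta_G-\zeta_{G^i})\,de_j\le\df(G)+C\,i\,f_j^2 .
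\end{equation}
For each $i\ge1$, the density of $a_i$ is at least $c(n)r^{2-n}$ on $\{|a-x_0''|<r/2\}$.

Let $G(a,r)$ be the box with center $x(a)$ and radius $r$. Set $W=\{|x''|<\frac14,\ |x'|<1\}$.

\begin{Lem}\label{l:moment}
If $\rho$ is small, and $\kappa$ is small depending on $\rho$ and $\delta$, then there are $b_j\in\RR^2$ so that
\[
\int_W|x'-b_j|^2\,de_j+\int_{|a|<1/2}\df(G(a,\rho))\,da\le Cf_j^2 .
\]
\end{Lem}

\begin{proof}
In this proof, $C$ is independent of $\rho,\delta,\kappa$, while $C'$ may depend on $\rho$ and $\delta$. For $|a|<\frac12$, define
\begin{gather*}
M(a)=\int_{|x'|<1}\chi_\rho(x''-a)\,de_j,\qquad
b(a)=\frac1{M(a)}\int_{|x'|<1}x'\,\chi_\rho(x''-a)\,de_j,\\
t(a)=M(a)-m(G(a,\rho))\ge0 .
\end{gather*}
By \eqr{e:key} and \eqr{e:top}, we have $d_j/2\le M\le C'd_j$. Let $b_j$ be the average of $b(a)$ over $|a|<\frac12$, and set
\[
X=\int_W|x'-b_j|^2\,de_j\ge\Var(G_0),\qquad\Xi=\kappa X+C'f_j^2 .
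\]
For $i\le N$, use the boxes $G(a_i,4^{-i})$ as the descendants of $G_0$. All of them satisfy \eqr{e:key}. Then \eqr{e:sum}, for $i=N$ and for $i=N-4$, gives
\begin{equation}\label{e:gains}
\int_{|a|<1/2}\Big(t(a)+\df(G(a,\rho))+\kappa\Var(G(a,256\rho))\Big)da\le C\,\Xi .
\end{equation}

The ball used for $\Var(G(a,256\rho))$ contains the support of $\zeta_{G(a,\rho)}$. Comparing $b(a)$ with the minimizer for that variance gives
\begin{equation}\label{e:var}
\int_{|x'|<1}|x'-b(a)|^2\chi_\rho(x''-a)\,de_j\le C\rho^2\Var(G(a,256\rho))+4t(a).
\end{equation}

Next we bound $\nabla b$. Move the center and the plane of $G(a,\rho)$ by a rigid motion $T$, and keep $z$ fixed. If $T$ is close to the identity, depending on $\rho$ and $\delta$, then the result is a box that satisfies \eqr{e:key} and has the same $H$. Therefore
\[
\int_{|x'|<1,\,|x''|<3/4}\chi_\rho\big((T^{-1}x)''-a\big)\,de_j\ge M(a)-t(a)-\df(G(a,\rho)).
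\]
The left side equals $M(a)$ at the identity, and its second derivatives in $T$ are at most $C'd_j$. Hence the square of its first derivative at the identity is at most $C'd_j\,(t(a)+\df(G(a,\rho)))$. The components of this derivative include the integrals of $\nabla\chi_\rho$ and of $x'\otimes\nabla\chi_\rho$. It follows that
\begin{equation}\label{e:slope}
d_j|\nabla b(a)|^2\le C'\big(t(a)+\df(G(a,\rho))\big).
\end{equation}

On $W$ we have $\int_{|a|<1/2}\chi_\rho(x''-a)\,da=1$. Combine \eqr{e:gains}, \eqr{e:var} and \eqr{e:slope} with the Poincar\'e inequality for $b(a)$. This gives
\[
X\le C\rho^2\,\Xi/\kappa+C'\,\Xi\le(C\rho^2+C'\kappa)X+C'f_j^2/\kappa .
\]
Choose $\rho$ with $C\rho^2\le\frac14$, and then $\kappa$ with $C'\kappa\le\frac14$. We can now absorb $X$, and the bound for the defect follows from \eqr{e:gains}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:straight}]
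Pass to a subsequence with $b_j\to b_\infty$. By Lemma \ref{l:moment}, the restriction of $e$ to $W$ is supported on $\{x'=b_\infty\}$. Since $K\subset\spt e$, Lemma \ref{l:onto} gives $K\cap W=\{x'=b_\infty\}\cap W$. Translate $\Sigma_j$ by $-b_j$, so that this plane becomes $L$.

Testing \eqr{e:C1} with fields that vanish on $L$ gives $(eI-2\sigma)\Pi=0$. Since $\sigma\ge0$ has trace $e$, it follows that $\sigma=\frac12e\,\Pi$. Then \eqr{e:C1} says that $e$ is constant along $L$. Lemma \ref{l:moment} also gives \eqr{e:moment} near the origin.

By the same lemma, there is $a$ with $|a|<\rho/4$, depending on $j$, so that $G=G(a,\rho)$ has $\df(G)\le Cf_j^2$. Center all descendants of $G$ on $L$. For each fixed $i$ and all large $j$, they satisfy \eqr{e:key} and \eqr{e:sum}, with a constant independent of $i$.

The density of $a_i$ is bounded below on $|a|<\rho/4$. On $B_{\rho/8}\cap\{|x'|>30r_i\}$, we have $\zeta_G-\zeta_{G^i}=1$. So the second term in \eqr{e:sum} gives \eqr{e:shell} on $B_{\rho/8}$. The first term and \eqr{e:key} give \eqr{e:thick} there. Finally, rescale $B_{\rho/8}$ to $B_2$.
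\end{proof}

\section{Instability}\label{s:unst}

We will show that the sequence in Proposition \ref{p:straight} cannot be stable. The following inequality comes from dilating the two directions normal to $L$.

\begin{Lem}\label{l:dil}
If $\Sigma$ is stable over $U$ and $\varphi\in C_c^\infty(U)$, then, with $\Phi=2\Pi S\Pi-\tr(\Pi S)\Pi$,
\begin{equation}\label{e:dil}
0\le\int\nabla\varphi^2\cdot\Phi x'+2\,|\nabla\varphi|^2|x'|^2E .
\end{equation}
\end{Lem}

\begin{proof}
Set $\xi=\varphi x'$. Expanding \eqr{e:second} gives
\begin{multline*}
\cB_A(D\xi,D\xi)-A:D(\varphi^2x')\\
=-\varphi^2(a_1-a_2)^2+2\varphi\,A\nabla\varphi\cdot\Phi x'+(\nabla\varphi\cdot A\nabla\varphi)(x'\cdot Sx').
\end{multline*}
The left side has nonnegative integral. The last term on the right is at most $|\nabla\varphi|^2|x'|^2E$. In the middle term, write $A=I-S$. Since $|\Phi x'|=|a_1-a_2||x'|$ and $\|S\|^2\le E$,
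\[
|2\varphi\,S\nabla\varphi\cdot\Phi x'|\le\varphi^2(a_1-a_2)^2+|\nabla\varphi|^2|x'|^2E .
\]
This proves the lemma.
\end{proof}

\subsection{Along the axis}
Most of the tilt is close to $L$. The next lemma shows that, once the axis is adjusted slightly, this part contributes little to \eqr{e:dil} on small balls.

\begin{Lem}\label{l:core}
For each $a_0\in L\cap B_{1/2}$, there are affine $(n-2)$-planes $L_j\to L$ so that, for $s\le\frac14$,
\begin{gather}
\lim_{\tau\to0}\limsup_j\,f_j^{-2}s^{-n}\int_{B_s(a_0)\cap\{|x'|<\tau\}}\dist^2(x,L_j)\,de_j\le Cs^2,\label{e:core}\\
\liminf_j\,f_j^{-2}s^{-n}\int_{B_{s/2}(a_0)}\dist^2(x,L_j)\,de_j\ge c>0 .\label{e:flux}
\end{gather}
The constants do not depend on $s$.
\end{Lem}

\begin{proof}
Set $\theta_j=f_j/\sqrt{d_j}$, so that $\theta_j\to0$. By \eqr{e:moment}, the measures $x'e_j/(\theta_jd_j)$ are locally bounded and subconverge to a measure on $L$. We first show that this limit is harmonic.

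Write $x'=(x_1,x_2)$. Given $\psi(x'')$ with compact support in $L\cap B_1$, consider the field with components
\[
\xi'=(\psi,0)+\tfrac14\Delta\psi\,(x_1^2-x_2^2,\,2x_1x_2),\qquad\xi''=-x_1\nabla\psi .
\]
It is divergence free. Multiply it by a cutoff in $x'$ that equals one near $L$. The resulting field $\xi$ satisfies
\[
S:D\xi=\tfrac12x_1\Delta\psi\,E+O\big(|x'|E''+|x'|^2E\big).
\]
Its divergence is supported away from $L$, so $\int\dv\xi\,d\nu_j=O(f_j^2)$ by Lemma \ref{l:basic}(1) and \eqr{e:moment}. Since $\sigma=\frac12e\,\Pi$, we have $\int E''=o(d_j)$. Hence $\int|x'|E''=o(f_j\sqrt{d_j})$. Now \eqr{e:inner} gives $\int x_1\Delta\psi\,de_j=o(\theta_jd_j)$, and the same holds for $x_2$. So in $B_1$ the limit is $g\,e$, where $g:L\cap B_1\to\RR^2$ is harmonic.

Let $\ell$ be the first order Taylor polynomial of $g$ at $a_0$, and set $L_j=\{x'=\theta_j\ell(x'')\}$. Fix a cutoff $\eta$ on $\RR^2$ that equals one on the unit disk and vanishes outside the disk of radius two. Set $\psi_a=\chi_\tau(x''-a)\,\eta(x'/\tau)$, and let $\beta_j(a)$ be the mean of $x'$ with respect to $\psi_ae_j$. For fixed $\tau$, we have $\beta_j(a)/\theta_j\to(\chi_\tau*g)(a)=g(a)$, uniformly in $a$. The triangle inequality gives
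\[
\int\dist^2(x,L_j)\,\psi_a\,de_j\le3\int|x'-\beta_j(a)|^2\psi_a\,de_j+Cd_j|\beta_j(a)-\theta_j\ell(a)|^2+C\tau^2f_j^2 .
\]
Integrate over $|a-a_0|<s+\tau$, and use \eqr{e:thick} at radius $3\tau$ and $|g-\ell|\le C|a-a_0|^2$. After dividing by $f_j^2$, the upper limit of the right side is at most $C\tau^2\log\frac1\tau+C(s+\tau)^{n+2}$. This proves \eqr{e:core}.

For \eqr{e:flux}, take a nonzero $\Psi\ge0$ supported in $B_{1/8}$ that equals a function $\psi(x'')$ near $L$. Let $\tilde\eta(x')$ equal one near $0$ and have small support. The field with components
\[
\xi'=-\tfrac12\Delta\psi\,\tilde\eta\,x',\qquad\xi''=\tfrac12\dv(\tilde\eta\,x')\,\nabla\psi
\]
is divergence free, is supported in $B_{1/4}$, and agrees with $\nabla\Psi$ on $L$. Scale $\Psi$ and $\xi$ to radius $s$ so that this agreement is kept. Then move them by rigid motions that take $L$ to $L_j$ and converge to the translation by $a_0$. We now have $|\nabla\Psi-\xi|\le Cs^{-2}\dist(x,L_j)$. By \eqr{e:inner} and \eqr{e:outer},
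\[
\int\Psi E=-\int(\nabla\Psi-\xi)\cdot P(y-c_1)-\frac12\int|y-c_1|^2\,S:D\xi .
\]
For $j$ large, the left side is at least $cs^{n-2}d_j$. The last term is $o(d_j)$, because $|y-c_1|\le Ch_j\to0$. Using \eqr{e:cross}, we conclude that
\[
c\,d_j\le Ch_j\Big(s^{-n}\int_{B_{s/2}(a_0)}\dist^2(x,L_j)\,de_j\Big)^{1/2}.
\]
This is \eqr{e:flux}.
\end{proof}

\subsection{Away from the axis}
By (K2), $(N_{Q-1})$ and \eqr{e:moment}, Lemma \ref{l:blow} applies on $B_2\setminus L$. Thus, along a subsequence,
\[
\sigma_j/f_j^2\to\sigma^*=\sum_i\nabla u_i\otimes\nabla u_i\,dx\qquad\text{on }B_2\setminus L .
\]
Its trace $e^*$ satisfies $e^*(\{|x'|>\tau\})\le C\log\frac1\tau$ by \eqr{e:shell}. We show next that, near a typical point of $L$, each $u_i$ looks like a multiple of $\log|x'|$.

\begin{Lem}\label{l:log}
There are $a_0\in L\cap B_{1/2}$, a sequence $s\to0$, and $\Lambda\ge0$ so that the rescalings $\sigma_s^*=s^{2-n}\sigma^*(a_0+s\,\cdot)$ satisfy
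\[
|x'|^2\sigma_s^*\to\Lambda\,\frac{x'\otimes x'}{|x'|^2}\,dx
\]
weakly as measures on $B_1$.
\end{Lem}

\begin{proof}
Let $v$ be one of the superharmonic functions from Lemma \ref{l:blow}. The logarithmic bound makes $\nabla v$ integrable up to $L$. Since $L$ has codimension two, $v\in W^{1,1}_{\rm loc}(B_2)$.

Let $\eta_\tau$ be the logarithmic cutoff that vanishes for $|x'|<\tau^2$ and equals one for $|x'|>\tau$. By the Cauchy--Schwarz inequality, $\int|\nabla v||\nabla\eta_\tau|\,dx\le C$. For each test function $\psi$ on $B_2$,
\[
\int\nabla v\cdot\nabla\psi\,dx=\lim_{\tau\to0}\Big(\int\psi\,\eta_\tau\,d(-\Delta v)-\int\psi\,\nabla v\cdot\nabla\eta_\tau\,dx\Big).
\]
Taking $\psi\ge0$ shows that the positive measure $-\Delta v$ on $B_2\setminus L$ is locally finite up to $L$. The same formula then shows that $\Delta v$ is a signed Radon measure on all of $B_2$. Hence so is each $\Delta u_i$.

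By the differentiation theorem for measures, almost every $a_0\in L\cap B_1$ has the following property. There are numbers $\lambda_i$ so that the total variation of $\Delta(u_i-\lambda_i\log|x'|)$ in $B_r(a_0)$ is $o(r^{n-2})$. Write $u_i-\lambda_i\log|x'|$ as a Newtonian potential plus a harmonic function, and sum over dyadic radii $r\ge s$. This gives
\[
s^{1-n}\int_{B_s(a_0)}\big|\nabla(u_i-\lambda_i\log|x'|)\big|\,dx\le Cs+Cs\sum_{r}r^{1-n}\,o(r^{n-2})\to0 .
\]
So the rescaled gradients converge in $L^1(B_1)$ to $\lambda_ix'/|x'|^2$.

Set $J(a,s)=s^{1-n}\int_{B_s(a)}|x'|\,de^*$. By Fubini's theorem,
\[
\sum_{m=1}^N\int_{L\cap B_1}J(a,2^{-m})\,da\le C\int\min\{1,2^N|x'|\}\,de^*\le CN .
\]
By Fatou's lemma, almost every $a_0$ has a sequence $s\to0$ along which $\int_{B_1}|x'|\,de_s^*$ is bounded. Along this sequence, \eqr{e:RH} improves the convergence of the gradients to $L^2$ on compact subsets of $B_1\setminus L$. Also, $|x'|^2e_s^*$ gives $B_1\cap\{|x'|<\tau\}$ mass at most $C\tau$. The lemma follows with $\Lambda=\sum\lambda_i^2$.
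\end{proof}

\begin{proof}[Proof of Theorem \ref{t:neck} for $n\ge3$]
Suppose that stable varifolds satisfy $(N_{Q-1})$ but not $(N_Q)$. Take the sequence from Proposition \ref{p:straight}, then $a_0$ and $\Lambda$ from Lemma \ref{l:log}, and then the planes $L_j$ from Lemma \ref{l:core}. In the two limits below, we first let $j\to\infty$ and then let $s\to0$ along the sequence from Lemma \ref{l:log}.

By \eqr{e:core}, the tilt that concentrates on the axis contributes at most $Cs^2$ to the left side of \eqr{e:flux}. The rest converges to $\Lambda|B_{1/2}|$. Thus $\Lambda>0$.

Let $\varphi\in C_c^\infty(B_1)$ be independent of $x'$ near $L$. The integrand in \eqr{e:dil} then has the form $|x'|^2M(x):S$, with $M$ continuous and compactly supported. Apply \eqr{e:dil} to $\Sigma_j$ with axis $L_j$ and with $\varphi$ moved and scaled to $B_s(a_0)$. Divide by $f_j^2s^{n-2}$. Again the axis contributes at most $Cs^2$, so in the limit
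\[
0\le\Lambda\int\Big(\frac{x'\cdot\nabla\varphi^2}{|x'|^2}+2|\nabla\varphi|^2\Big)dx
=2\Lambda\Big(\int|\nabla\varphi|^2dx-\pi\int_L\varphi^2\,d\cH^{n-2}\Big).
\]
Take $\varphi=\psi(x'')\eta(x')$, where $\psi\ne0$ is fixed and $\eta=1$ near $0$. A logarithmic cutoff makes the $W^{1,2}(\RR^2)$ norm of $\eta$ as small as we like. The right side is then negative, which is a contradiction. This completes the induction.
\end{proof}

\section{Bernstein theorems}\label{s:bern}

We first finish the proof of the height estimate, and then deduce the remaining theorems.

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{t:neck} for $n=2$]
If $\Sigma$ is stable, then so is $\Sigma\times\RR$. To see this, let $t$ be the new coordinate and write a vector field as $X+a\,\partial_t$. Its second variation integrand is that of $X(\cdot,t)$ on $\Sigma$, plus
\[
|(\partial_tX)^\perp|^2+2\big(\partial_ta\,\dv_\Sigma X-\partial_tX\cdot\nabla^Ta\big).
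\]
After an integration by parts in $t$, the last term becomes $-2\dv_\Sigma(a\,\partial_tX)$, which has integral zero.

If the theorem failed for surfaces, we could take the sequence from Lemma \ref{l:fail} with $\delta=1$. The case $n=3$, applied to $\Sigma_j\times\RR$, would cover $Y(B_1)$ by $Q$ balls of radius $C\sqrt{\cE_j}=o(h_j)$. This contradicts Lemma \ref{l:basic}(4).
\end{proof}

\subsection{Local estimates}

\begin{proof}[Proof of Theorem \ref{t:almgren}]
Stable varifolds satisfy $(N_Q)$, so (1) and (3) follow from Proposition \ref{p:cons}. For (2), apply Theorem \ref{t:lip}, rescaled to $B_1$, with $t=\cE^{\gamma/4}$. The exceptional set lies in $\Omega_{ct}$. By \eqr{e:bad} and (1), its measure and mass are at most $Ct^{-1-\gamma}\cE^{1+\gamma}\le C\cE^{1+\gamma/2}$. The Lipschitz constant is at most $C\cE^{\gamma/(8n)}$. Now decrease $\gamma$, which preserves (1) by H\"older's inequality.
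\end{proof}

\subsection{Entire varifolds}

\begin{proof}[Proof of Theorem \ref{t:gap}]
The density bound and $\mathfrak h(R)=o(R)$ give $\nu(B_R)\le(Q+\frac12)|B_R|$ for $R$ large. By \eqr{e:outer},
\begin{equation}\label{e:RP}
D(0,R)\le C\,\mathfrak h(2R)^2=o(R^2).
\end{equation}
So $\Sigma$ is $(Q,\epsilon)$-flat over $B_R$ for all large $R$. Proposition \ref{p:cons}(2) then gives $D(0,R)\ge2D(0,\theta R)$ for these $R$.

If $E$ is not zero almost everywhere, iteration gives $D(0,R)\ge cR^{2\alpha}$ for $R$ large. The lower bound for $\mathfrak h$ follows from \eqr{e:RP}. If $E=0$ almost everywhere, then Theorem \ref{t:neck} shows that $y$ takes at most $Q$ values on the support. By the constancy theorem, $\Sigma$ is a finite sum of horizontal planes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bern}]
Colding and Minicozzi \cite{CM1} showed that a proper stationary integral varifold with $\mathfrak h(R)=O(R^\beta)$ for some $\beta<1$ has finite density at infinity. So Theorem \ref{t:gap} applies with some $Q$. Its second alternative contradicts $\mathfrak h(R)=O(R^{\alpha/2})$.
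\end{proof}

\begin{thebibliography}{CFRS}

\bibitem[Al]{Al} W.K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.

\bibitem[A]{A} F.J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[BMW]{BMW} S. Becker-Kahn, P. Minter, and N. Wickramasekera, \emph{On the nature of stationary integral varifolds near multiplicity 2 planes}, arXiv:2507.13148.

\bibitem[Be]{Be} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025), 1--34.

\bibitem[BBS]{BBS} G. Bouchitt\'e, G. Buttazzo, and P. Seppecher, \emph{Energies with respect to a measure and applications to low dimensional structures}, Calc. Var. Partial Differential Equations 5 (1997), 37--54.

\bibitem[BDD]{BDD} C. Brena, S. Decio, and C. De Lellis, \emph{Remarks and conjectures on stationary varifolds}, arXiv:2503.00651.

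\bibitem[CFRS]{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, and J. Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. 224 (2020), 187--252.

\bibitem[CM1]{CM1} T.H. Colding and W.P. Minicozzi II, \emph{Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem[CM2]{CM2} T.H. Colding and W.P. Minicozzi II, \emph{Liouville theorem for immersed minimal surfaces in any codimension}, arXiv:2605.15038.

\bibitem[DT]{DT} G. David and T. Toro, \emph{Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. 215 (2012), no. 1012.

\bibitem[DMS]{DMS} C. De Lellis, P. Minter, and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, arXiv:2304.11553.

\bibitem[DS1]{DS1} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011), no. 991.

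\bibitem[DS2]{DS2} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014), 1831--1884.

\bibitem[De]{De} G.H. Derrick, \emph{Comments on nonlinear wave equations as models for elementary particles}, J. Math. Phys. 5 (1964), 1252--1254.

\bibitem[G]{G} F.W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973), 265--277.

\bibitem[HS]{HS} J. Hirsch and L. Spolaor, \emph{Dimension of the singular set for $2$-valued stationary Lipschitz graphs}, arXiv:2401.00279.

\bibitem[HLW]{HLW} H. Hong, H. Li, and G. Wang, \emph{The stable Bernstein theorem in $\RR^7$}, arXiv:2609.15720.

\bibitem[J]{J} P.W. Jones, \emph{A complete bounded complex submanifold of $\CC^3$}, Proc. Amer. Math. Soc. 76 (1979), 305--306.

\bibitem[KW]{KW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area minimizing currents: a uniform height bound, estimates away from branch points of rapid decay, and uniqueness of tangent cones}, preprint, 2023.

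\bibitem[L]{L} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. (2) 149 (1999), 785--829.

\bibitem[Me]{Me} U. Menne, \emph{A Sobolev Poincar\'e type inequality for integral varifolds}, Calc. Var. Partial Differential Equations 38 (2010), 369--408.

\bibitem[M]{M} M.J. Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. 19 (1984), 57--84.

\bibitem[R]{R} E.R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.

\bibitem[SS]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem[Si]{Si} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ., vol. 3, 1983.

\bibitem[W]{W} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. (2) 179 (2014), 843--1007.

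\end{thebibliography}
\end{document}
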